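\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
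\newcommand{\oF}{\overline{F}}

\begin{document}

\title{A Local $r$-Trace Formula and a Reciprocity Law for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We obtain a geometric expansion of the local $r$-trace formula for the inner forms of $\GL_n$ over a $p$-adic field, for every representation $r$ of the dual group and every $p$. It comes from an extension of the Lubin--Tate reciprocity law to height $n$: the distribution of a Weil group element acting on the Tate module of a random formal module converges $\ell$-adically, and the limit is a kernel for the local Langlands correspondence. The main step expresses Frobenius traces on the cohomology of a smooth rigid variety as limits of point counts, with no hypothesis on its reduction.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a reductive group over a $p$-adic field $F$ and $r$ a finite-dimensional representation of its $L$-group. A discrete series representation $\pi$ of $G$ determines an integer
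$$m_r(\pi):=-\ord_{s=0}L(s,\pi,r),$$
the dimension of the invariants of its Langlands parameter in $r$. As $r$ varies, these integers record information on the groups from which $\pi$ is a functorial lift. Their global analogues underlie the proposal of Langlands \cite{L04}, which calls for trace formulas weighted by orders of poles. These are the $r$-trace formulas of \cite{A17}.

Beuzart-Plessis and Wan \cite[\S 7]{BW} posed the local problem of finding a geometric expansion of
$$I^r_{disc}(f):=\sum_{\pi\ \mathrm{discrete}} m_r(\pi)\Tr\pi(f).$$
They solved it for $G=\GL_{2n}(F)$ and $r=\wedge^2$. In that case $m_r(\pi)$ is the multiplicity of the Shalika model, which they compute as an integral of germs of the character of $\pi$. This method needs a spherical variety adapted to $r$, and one is available only for a short list of representations. To treat all $r$, for instance multiple tensor products or high symmetric powers, we shall recover the Langlands parameter itself from the character.

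For $\GL_1$ this is done by the reciprocity law of Lubin and Tate \cite{LT}. For $\GL_n$ the correspondence is characterized by epsilon factors of pairs \cite{HT,He}, or by the $\ell$-adic cohomology of deformation spaces \cite{Sc}. Its description by types is complete in the essentially tame case and partial in general \cite{BH}. The known fixed point formulas on the Lubin--Tate tower \cite{Str,Sh} compute traces of elements of $\GL_n(F)$ and of its anisotropic inner form, so they see the Jacquet--Langlands correspondence but not the Weil group. Here we prove a fixed point formula for elements of the Weil group. It gives a formula for the correspondence whose statement involves only characters and torsion points of formal groups, and from it the local $r$-trace formula for all $r$.

\subsection{Main results}\label{main results}

Let $\CO$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q$ the order of the residue field. An element $w$ of the Weil group $W_F$ has \emph{degree} $j$ if it induces $x\mapsto x^{q^j}$ on the residue field of $\oF$. Compact groups and their cosets carry Haar measures of mass one. Let $D$ be the central division algebra over $F$ of invariant $1/n$, and let $v(\gamma)$ be the valuation of the reduced norm of $\gamma\in D^\times$. A representation $\rho\in\Irr(D^\times)$ has a character $\Theta_\rho$ and a semisimple Langlands parameter $\phi_\rho:W_F\to\GL_n(\BC)$. We also evaluate $\Theta_\rho$ on regular elliptic elements of $\GL_n(F)$, by matching characteristic polynomials.

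Each $\gamma\in D^\times$ with $v(\gamma)=j\geqslant1$ is the Frobenius endomorphism of a one-dimensional formal $\CO$-module $\Sigma_\gamma$ of height $n$ over $\BF_{q^j}$. The deformations $X_u$ of $\Sigma_\gamma$ are parametrized by $u=(u_1,\dots,u_{n-1})$ with $|u_i|<1$. If $w$ has degree $j$ and fixes $u$, it acts on the Tate module of $X_u$ through a conjugacy class
$$g_\gamma(w,u)\subset\GL_n(\CO).$$
For $n=1$ there is no parameter, and the Lubin--Tate law says that $w^{-1}$ corresponds to $\gamma\, g_\gamma(w)^{-1}$ under class field theory. For $n>1$ the class depends on $u$, and we average over $u$ as follows.

Given an integer $N\geqslant1$, put $F_0=F$ and let $F_i$ be the compositum of all extensions of $F$ of degree at most $N[F_{i-1}:F]$. Let $K_i(w)$ be the fixed field of $w$ in $F_iF^{\ur}$. It is a finite extension of $F$, whose maximal ideal we denote by $\mathfrak m_i(w)$. Let $P_{F_1}$ be the wild inertia group of $F_1$. For a locally constant class function $h:\GL_n(\CO)\to\BQ$, set
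$$J_N(\gamma,w,h):=\int_{P_{F_1}}\ \int_{\mathfrak m_1(w\tau)\times\dots\times\mathfrak m_{n-1}(w\tau)}h\big(g_\gamma(w\tau,u)\big)\,du\,d\tau .$$
This is a finite weighted average of values of $h$, and a rational number.

\begin{thm}\label{thm reciprocity}
Let $v(\gamma)=\deg w=j\geqslant1$ and let $h$ be supported on regular elliptic elements. There is a rational number $J(\gamma,w,h)$, locally constant in $\gamma$ and $w$, such that
$$\lim_{N\to\infty}J_N(\gamma,w,h)=J(\gamma,w,h)\quad\text{in }\BQ_\ell\text{ for every prime }\ell\neq p.$$
For every $\rho\in\Irr(D^\times)$,
$$\int_{v(\gamma)=j}\Theta_\rho(\gamma)J(\gamma,w,h)\,d\gamma=q^{j(n-1)/2}\,\Tr\phi_\rho(w^{-1})\int_{\GL_n(\CO)}\Theta_\rho(g)h(g)\,dg .$$
\end{thm}

\begin{rmk}
The topology matters. Take $n=q=j=2$ and $\gamma=\varpi$, let $w$ fix a cube root $\lambda$ of $-\varpi$, and let $h$ be the characteristic function of the matrices of order $3$ modulo $\varpi$. In the standard coordinate, $X_u[\varpi]$ has a Galois-stable line if $|u|>|\lambda|^2$. Otherwise its nonzero points, divided by $\lambda$, reduce to the roots of $Y^3+aY+1$, where $a\in\BF_4$ is the residue of $u/\lambda^2$. This cubic is irreducible exactly when $a\neq0$. Hence $J_N=3\cdot4^{-2e/3}$ for $N$ large, where $e$ is the ramification index of $F_1/F$. The real limit is $0$ and the $\ell$-adic limit is $3$.
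\end{rmk}

For $m\geqslant1$ put $U_m=1+\varpi^m\CO_D$. Let $h_m$ be the characteristic function, scaled to have integral one, of the set of $1+\varpi^mY$ where $Y\in M_n(\CO)$ has an Eisenstein characteristic polynomial. The function $J(\cdot,\cdot,h_m)$ computes the correspondence in both directions.

\begin{cor}\label{cor both ways}
Let $\rho\in\Irr(D^\times)$ be trivial on $U_m$ and let $j\geqslant1$.
\begin{enumerate}[(i)]
\item If $\deg w=j$, then
$$\dim(\rho)\Tr\phi_\rho(w^{-1})=q^{-j(n-1)/2}\int_{v(\gamma)=j}J(\gamma,w,h_m)\,\Theta_\rho(\gamma)\,d\gamma .$$
\item If $\phi_\rho$ is irreducible and $v(\gamma)=j$, then
$$\dim(\rho)\,\Theta_\rho(\gamma^{-1})=q^{-j(n-1)/2}\int_{\deg w=j}J(\gamma,w,h_m)\Tr\phi_\rho(w)\,dw .$$
\end{enumerate}
\end{cor}

A semisimple representation of $W_F$ is determined by its traces at the elements $w^{-1}$ with $\deg w\geqslant1$. So (i) characterizes the correspondence, including the wild and primitive cases.

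Now let $G=\GL_b(D')$ be an inner form of $\GL_n(F)$, with $D'$ a division algebra, and put $\epsilon_G=(-1)^{b-1}$. Fix a unitary central character $\chi$. A discrete series of $G$ has \emph{level at most $m$} if its Jacquet--Langlands transfer to $D^\times$ is trivial on $U_m$. A cusp form $f$ with central character $\chi^{-1}$ has level at most $m$ if it is a combination of matrix coefficients of such representations; this holds for $m$ large. Write $O_\gamma(f)$ for its orbital integrals, and fix a set $S_m$ of regular representatives of the finite group $D^\times/F^\times U_m$.

\begin{thm}\label{thm r trace}
Let $r$ be any algebraic representation of $\GL_n(\BC)$, and let $a_r(\gamma)$, $\gamma\in S_m$, be the numbers defined by \eqref{def ar}. For every discrete series $\pi$ of $G$ with central character $\chi$ and level at most $m$,
$$m_r(\pi)=\epsilon_G\sum_{\gamma\in S_m}a_r(\gamma)\Theta_\pi(\gamma).$$
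For every cusp form $f$ with central character $\chi^{-1}$ and level at most $m$,
$$I^r_{disc}(f)=\epsilon_G\sum_{\gamma\in S_m}a_r(\gamma)\,O_{\gamma^{-1}}(f).$$
\end{thm}

The content of the theorem lies in the definition of $a_r$, which uses no representation of $G$ or of $W_F$. One convolves limits of averages of the above kind on $D^\times$, integrates over $w$ and takes residues of the resulting generating series. This parallels the logarithmic derivatives of \cite{L04}, with the elements $w$ in the role of primes.

All of this rests on a general fixed point formula. Let $\BB^d$ be the closed unit polydisc. For a function $\varphi(w',x)$ put
$$\Av_{N,w}(\varphi):=\int_{P_{F_1}}\ \int_{\CO_{K_1(w\tau)}\times\dots\times\CO_{K_d(w\tau)}}\varphi(w\tau,x)\,dx\,d\tau .$$

\begin{thm}\label{thm volume}
Let $w\in W_F$ have degree $j\geqslant1$ and fix a finite extension $E$ of $F$. Let $Y$ be a quasi-compact separated rigid variety over $E$ with an \'etale morphism $Y\to\BB^d$. Let $n_Y(w',x)$ be the number of points of the fibre $Y_x(\oF)$ fixed by $w'$. Then for every $\ell\neq p$ we have in $\BQ_\ell$
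$$\sum_i(-1)^i\Tr\big(w^{-1}\mid H^i_c(Y_C,\BQ_\ell)\big)=\lim_{N\to\infty}q^{jd}\Av_{N,w}(n_Y),$$
where $C$ is the completion of $\oF$.
\end{thm}

By inclusion and exclusion, this computes the Lefschetz number of $w$ on every smooth quasi-compact separated rigid variety, in particular on every smooth proper variety over $F$. For good reduction, Weil's formula relates volumes to Frobenius traces. The closest result for bad reduction is the trace formula of Nicaise and Sebag \cite{NS}, which follows work of Denef and Loeser \cite{DL}; see also \cite{HL}. It concerns tame monodromy and requires a tameness hypothesis, without which it can fail \cite{Nic}. Theorem \ref{thm volume} assumes neither tameness nor resolution of singularities.

\begin{rmk}
The results have the following limits. The coefficients $a_r(\gamma)$ are built from limits of finite counts, for which we give no rate of convergence. They are not in closed form as in the case $r=\wedge^2$ of \cite{BW}. We treat only inner forms of general linear groups. Finally, we use the known description of the cohomology of the Lubin--Tate tower, so we obtain a formula for the local Langlands correspondence and not a new proof of it.
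\end{rmk}

\subsection{Organization of the paper and remarks on the proofs}

Section \ref{preliminaries} collects conventions and the facts we need on \'etale cohomology. In Section \ref{reciprocity} we define $J(\gamma,w,h)$ as a Lefschetz number, a compactly supported variant of the test functions of Scholze \cite{Sc}. We state its spectral and geometric expansions and deduce Theorem \ref{thm reciprocity}. The spectral expansion, in Section \ref{spectral}, is a restatement of non-abelian Lubin--Tate theory.

The new work is in Section \ref{geometric}, where Theorem \ref{thm volume} is proved. Over an extension of ramification index $e$, the volume of a semistable curve is an exponential polynomial in $e$ whose value at $e=0$ gives a Frobenius trace. This is the mechanism behind the motivic nearby fibre of Denef and Loeser, and the $\ell$-adic limit performs the evaluation at $e=0$. In higher dimension semistable models are not known to exist. Alterations do not obviously replace them, because most rational points do not lift to an alteration. We therefore fibre by curves, as in the proof of Grothendieck's trace formula \cite{Del}, and take each coordinate in a field that is large compared with the previous ones. The sheaves that appear are wildly ramified at many of the points over which we integrate. The key point, Proposition \ref{prop wild}, is that after averaging over wild inertia these points contribute nothing in the limit.

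Section \ref{applications} contains the proof of Corollary \ref{cor both ways}, and Section \ref{r trace} that of Theorem \ref{thm r trace}.

\section{Preliminaries}\label{preliminaries}

\subsection{Fields, measures, notations}\label{fields}

For a finite extension $K\subset\oF$ of $F$ we write $\Gal_K\supset I_K\supset P_K$ for the absolute Galois, inertia and wild inertia groups, $\CO_K$ for the ring of integers and $v_K$ for the normalized valuation. Such a field has only finitely many extensions of each degree, so the fields $F_i$ are finite and Galois over $F$.

Let $w$ have degree $j\geqslant1$. The fields $K_i(w)$ are those used by Neukirch to construct the reciprocity map \cite[IV, \S4]{Neu}. They increase with $i$, have residue field $\BF_{q^j}$, and satisfy $K_i(w)F^{\ur}=F_iF^{\ur}$. In particular
$$[K_i(w):F]\leqslant j[F_i:F],\qquad P_{K_i(w)}=P_{F_i},\qquad K_i(w\tau)=K_i(w)\ \text{ for }\tau\in P_{F_i}.$$
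An element of $\Gal_K$ that induces the arithmetic Frobenius of the residue field of $K$ is called a \emph{Frobenius lift} for $K$. Thus $w$ is a Frobenius lift for $K_i(w)$.

The groups $P_K$ and $\CO_K$ are pro-$p$, so their Haar measures take values in $\BZ[1/p]$ on compact open sets. We may therefore integrate locally constant functions with values in $\BZ/\ell^k$, where $\ell$ always denotes a prime different from $p$.

\subsection{Representations}\label{representations}

The reciprocity map sends uniformizers to geometric Frobenius elements. We write $a(w)\in F^\times$ for the element corresponding to $w^{-1}$. For $\rho\in\Irr(D^\times)$, $\phi_\rho$ is the representation of $W_F$ underlying the Weil--Deligne parameter of the corresponding discrete series of $\GL_n(F)$. It is a direct sum of pairwise non-isomorphic irreducible representations. If $\rho$ has central character $\chi$, then $\det\phi_\rho(w^{-1})=\chi(a(w))$.

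Let $\Pi_2(G,\chi)$ be the set of discrete series of $G$ with central character $\chi$. The regular elliptic classes of $G$ are identified with the regular classes of $D^\times$. If $\pi\in\Pi_2(G,\chi)$ corresponds to $\rho$, then $\Theta_\pi=\epsilon_G\Theta_\rho$ on these classes \cite{DKV}. A cusp form $f$ with central character $\chi^{-1}$ is a finite sum of matrix coefficients of representations $\pi^\vee$ with $\pi\in\Pi_2(G,\chi)$. For $\gamma$ regular elliptic, Harish-Chandra's formula (see \cite[\S2.5]{BW}) gives
\begin{equation}\label{orbital}
O_\gamma(f):=\int_{F^\times\backslash G}f(x^{-1}\gamma x)\,dx=\sum_{\pi\in\Pi_2(G,\chi)}\Tr\pi(f)\,\Theta_\pi(\gamma^{-1}).
\end{equation}

\subsection{Lefschetz numbers}\label{lefschetz}

Rigid varieties are regarded as adic spaces. Let $X$ be smooth, quasi-compact and separated over a finite extension $E$ of $F$, and let $R=\BZ/\ell^k$. Constructible sheaves are meant in the sense of \cite[\S2.7]{Hub96}: they are locally constant of finite type along strata that are Boolean combinations of quasi-compact open sets. Let $D_{ctf}(X,R)$ be the category of complexes of finite Tor-dimension with constructible cohomology. As for schemes \cite[\S4]{Del}, its objects are represented by bounded complexes of flat constructible sheaves.

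For $\CG\in D_{ctf}(X,R)$, $w\in W_E$ and $x\in X(\oF)$ fixed by $w$, put
$$\Lef(w;X,\CG):=\Tr(w^{-1}\mid R\Gamma_c(X_C,\CG)),\qquad t_\CG(w,x):=\Tr(w^{-1}\mid\CG_x).$$
Write $\Lef(w;X)$ for the alternating trace of $w^{-1}$ on $H^*_c(X_C,\BQ_\ell)$. We use three facts.
\begin{enumerate}[(L1)]
\item For a smooth morphism $f$ between such varieties, $Rf_!$ preserves $D_{ctf}$ and is compatible with composition and base change \cite[\S\S5.4, 5.5 and Theorem 6.2.2]{Hub96}.
\item $\Lef(w;X)$ lies in $\BZ_\ell$ and reduces to $\Lef(w;X,R)$ \cite[\S3]{Hub98a}. If $\deg w\geqslant1$, it is an integer independent of $\ell$ \cite{Mie}.
\item Let $X\to X/\Gamma$ be a right torsor under a finite group $\Gamma$. For $\gamma\in\Gamma$, let $\Lef(w,\gamma;X)$ be the alternating trace on $H^*_c(X_C,\BQ_\ell)$ of pull-back by $y\mapsto w(y)\gamma^{-1}$. It is divisible in $\BZ_\ell$ by the order of the centralizer $Z(\gamma)$. If $M$ is an $R[\Gamma]$-module that is finite and free over $R$, with associated local system $\CL_M$, then
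$$\Lef(w;X/\Gamma,\CL_M)=\sum_{[\gamma]}\frac{\Lef(w,\gamma;X)}{|Z(\gamma)|}\Tr(\gamma^{-1}\mid M),$$
the sum being over conjugacy classes. Indeed $R\Gamma_c(X_C,R)$ is a perfect complex of $R[\Gamma]$-modules for every $k$, by the projection formula, so the formalism of non-commutative traces \cite[\S\S4--5]{Del} applies.
\end{enumerate}

\section{A reciprocity law for formal modules}\label{reciprocity}

\subsection{Lubin--Tate spaces}\label{LT spaces}

Let $\Sigma$ be the formal $\CO$-module of dimension one and height $n$ over $\BF_q$ whose Frobenius $\Pi$ satisfies $\Pi^n=\varpi$. Its endomorphism ring over $\overline{\BF}_q$ is $\CO_D$. If $v(\gamma)=j\geqslant1$, twisting by the unit $\gamma\Pi^{-j}$ gives the form $\Sigma_\gamma$ of $\Sigma$ over $\BF_{q^j}$ with Frobenius $\gamma$. Its universal deformation is defined over $\CO_{E_j}[[u_1,\dots,u_{n-1}]]$, where $E_j/F$ is unramified of degree $j$ \cite{Dr}; we fix such coordinates. The bases of the $\varpi^m$-torsion form a right torsor $\CM_{\gamma,m}$ under $\GL_n(\CO/\varpi^m)$ over the open unit polydisc. Its base change $\CM_m$ to $C$ does not depend on $\gamma$.

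For $0<|\lambda|<1$, let $\CM^\lambda_{\gamma,m}$ be the affinoid lying over $\{|u_i|\leqslant|\lambda|\}$. If $|\lambda|$ is close enough to $1$, in terms of $m$ only, the natural maps
\begin{equation}\label{tube}
H^i_c((\CM^\lambda_{\gamma,m})_C,\BQ_\ell)\longrightarrow H^i_c(\CM_m,\BQ_\ell)
\end{equation}
are isomorphisms. This follows from the algebraizability of the deformation spaces \cite[Theorem 2.3.1]{Str} and from \cite[Theorem 2.9]{Hub98b} and \cite[Theorem 3.3]{Hub98a}; compare \cite[Proposition 3.5]{Sh}.

Let $\deg w=j$. The fields $K_1(w)$ have unbounded ramification, so we may take $\lambda$ fixed by $w$. For a class function $h$ on $\GL_n(\CO/\varpi^m)$ define
\begin{equation}\label{def J}
J(\gamma,w,h):=\sum_{[g]}\frac{\Lef(w,g;\CM^\lambda_{\gamma,m})}{|Z(g)|}\,h(g).
\end{equation}
We have $\Lef(w,g;\CM^\lambda_{\gamma,m})=\Lef(w;Y_g)$, where $Y_g$ is the unramified twist of $\CM^\lambda_{\gamma,m}$ over $E_j(\lambda)$ on whose points $w$ acts by $y\mapsto w(y)g^{-1}$. By (L2), the coefficients in \eqref{def J} are rational and independent of $\ell$. If $h(g)=\Tr(g^{-1}\mid M)$ for a representation $M$, then $J(\gamma,w,h)$ is the alternating trace of $w^{-1}$ on
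\begin{equation}\label{J as trace}
\big(H^*_c(\CM_m,\overline{\BQ}_\ell)\otimes M\big)^{\GL_n(\CO)},
\end{equation}
for the Galois action defined by $\Sigma_\gamma$. So $J$ depends neither on $m$, nor on $\lambda$, nor on the coordinates. We fix an isomorphism $\overline{\BQ}_\ell\simeq\BC$.

\subsection{The two expansions}

\begin{thm}\label{thm expansions}
Let $h$ be a locally constant class function on $\GL_n(\CO)$ and let $\deg w=j\geqslant1$.
\begin{enumerate}[(i)]
\item If $h$ is $\BQ$-valued, $v(\gamma)=j$ and $\lambda$ is as above, then in $\BQ_\ell$
$$J(\gamma,w,h)=\lim_{N\to\infty}q^{j(n-1)}\Av_{N,w}\big((w',x)\mapsto h(g_\gamma(w',\lambda x))\big).$$
\item $J(\gamma,w,h)$ is locally constant in $\gamma$ and $w$. For $\rho\in\Irr(D^\times)$, with the representations $\pi_i$ and $\sigma_i$ of Theorem \ref{thm NALT},
$$\int_{v(\gamma)=j}\Theta_\rho(\gamma)J(\gamma,w,h)\,d\gamma=q^{j(n-1)/2}\sum_i(-1)^{n-1+i}\Tr\pi_i(h)\Tr\sigma_i(w^{-1}).$$
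\end{enumerate}
\end{thm}

Part (ii) is proved in Section \ref{spectral} and part (i) in Section \ref{geometric}. We first deduce Theorem \ref{thm reciprocity}.

\subsection{Proof of the reciprocity law}

\begin{lem}\label{lem boundary}
If $h$ is supported on regular elliptic elements, there is $\varepsilon<1$ such that $h(g_\gamma(w,u))=0$ whenever $\max_i|u_i|>\varepsilon$.
\end{lem}

\begin{proof}
The support of $h$ and the Grassmannians of $\CO^n$ are compact. Hence there is $m$ such that no element of the support preserves a proper nonzero direct summand of $(\CO/\varpi^m)^n$. We find such a summand in $X_u[\varpi^m]$ by the usual construction of canonical subgroups.

The quantity $\max(|\varpi|,|u_1|,\dots,|u_{n-1}|)$ does not depend on the coordinates. We may therefore put $u_0=\varpi$ and use coordinates with $[\varpi](T)\equiv u_iT^{q^i}$ modulo $(u_0,\dots,u_{i-1},T^{q^i+1})$ \cite{Dr}. Put $c=q^{nm}$. If $v_F(u_k)<(c^2+c)^{1-n}$ for some $k$, then there is $1\leqslant i\leqslant n-1$ with
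$$\beta:=\min_{k<i}v_F(u_k)>(c^2+c)\,v_F(u_i).$$
For $1\leqslant a\leqslant m$, the coefficient of $T^{q^{ia}}$ in $[\varpi^a](T)$ has valuation at most $c\,v_F(u_i)$, and all earlier coefficients have valuation at least $\beta$. By the Newton polygon, this series has exactly $q^{ia}$ zeros of valuation greater than $c\,v_F(u_i)$. The points of $X_u[\varpi^m]$ of such valuation thus form a free $\CO/\varpi^m$-module of rank $i$. It is a direct summand stable under $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm reciprocity}]
Choose $\lambda$ as in \S\ref{LT spaces} with $|\lambda|\geqslant\varepsilon$. For $N$ large, $\lambda$ lies in each $K_i(w\tau)$, and its normalized valuation $b_i$ there is independent of $\tau$. The ideal generated by $\lambda$ has measure $q^{j(1-b_i)}$ in $\mathfrak m_i(w\tau)$. By the lemma, $J_N(\gamma,w,h)$ is $\prod_iq^{-jb_i}$ times the $N$-th term of the limit in Theorem \ref{thm expansions}(i). Any given positive integer divides $b_i$ for $N$ large, so $q^{-jb_i}\to1$ in $\BQ_\ell$. This gives the convergence.

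By Theorem \ref{thm NALT}, $(-1)^{n-1+i}\Tr\pi_i(h)=\int\Theta_\rho(g)h(g)\,dg$ for every $i$, and $\phi_\rho=\bigoplus_i\sigma_i$. The identity now follows from Theorem \ref{thm expansions}(ii).
\end{proof}

\section{The spectral side}\label{spectral}

Put $H^i=\varinjlim_mH^i_c(\CM_m,\overline{\BQ}_\ell)$ and
$$\Delta=\{(\gamma,w)\in D^\times\times W_F:\ v(\gamma)=\deg w\}.$$
The group $\GL_n(\CO)\times\Delta$ acts on $H^i$. The action of $\Delta$ comes from the action of $D^\times$ on the Rapoport--Zink space and from its Weil descent datum. For $v(\gamma)\geqslant1$, the element $(\gamma,w)$ acts as $w$ does through the rational structure $\CM_{\gamma,m}$. Since $\Delta/\CO_D^\times=W_F$, the space $\Hom_{\CO_D^\times}(\rho,H^i)$ is a representation of $\GL_n(\CO)\times W_F$. The following is due to Harris and Taylor \cite[Theorem VII.1.5]{HT}. The individual cohomology groups were determined by Boyer \cite{Boy}, and \cite{Dat} gives the formulation with compact supports.

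\begin{thm}\label{thm NALT}
Let $\rho\in\Irr(D^\times)$. There is a numbering $\sigma_0,\dots,\sigma_{d_\rho-1}$ of the irreducible constituents of $\phi_\rho$, and there are irreducible representations $\pi_0,\dots,\pi_{d_\rho-1}$ of $\GL_n(F)$, such that
$$\sum_i(-1)^i\big[\Hom_{\CO_D^\times}(\rho,H^i)\big]=\sum_{i=0}^{d_\rho-1}(-1)^{n-1+i}\big[\pi_i^\vee\boxtimes\sigma_i|\cdot|^{(1-n)/2}\big].$$
Here $\pi_0$ is the discrete series corresponding to $\rho$, the $\pi_i$ with $i>0$ are not generic, and $\Theta_{\pi_i}=(-1)^{n-1+i}\Theta_\rho$ on regular elliptic elements.
\end{thm}

As a check on the normalizations, the case $n=1$ is the Lubin--Tate law. For $\rho$ trivial, the $\GL_n(\CO)$-invariants give the cohomology $\overline{\BQ}_\ell(1-n)$ of the polydisc.

\begin{proof}[Proof of Theorem \ref{thm expansions}(ii)]
We may assume that $h(g)=\Tr(g^{-1}\mid M)$. By \eqref{J as trace}, $J(\gamma,w,h)$ is the value at $(\gamma,w)^{-1}$ of the character of a finite-dimensional virtual representation $H_M$ of $\Delta$. The action of $\CO_D^\times$ is smooth and that of $I_F$ is quasi-unipotent, so this character is locally constant. Averaging over $\CO_D^\times$ shows that the integral in (ii) is the trace of $w^{-1}$ on $\Hom_{\CO_D^\times}(\rho,H_M)$. We conclude by Theorem \ref{thm NALT}, since $\dim(\pi_i^\vee\otimes M)^{\GL_n(\CO)}=\Tr\pi_i(h)$ and $|w^{-1}|=q^{-j}$.
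\end{proof}

\section{The geometric side}\label{geometric}

We prove Theorem \ref{thm volume}, first treating curves and then integrating one coordinate at a time.

\subsection{Tame twists of a curve}

In this subsection and the next, $K$ is a finite extension of $F$ whose residue field has $Q$ elements, and $w$ is a Frobenius lift for $K$. Let $V$ be a quasi-compact separated curve over $K$ with an \'etale map $x:V\to\BB^1$. It has no proper component, so it is affinoid \cite{FM}. Let a finite group $\Gamma$ act freely on $V$ on the right, preserving $x$.

There are finitely many continuous homomorphisms $\xi:\Gal_K\to\Gamma$. For each of them, let $V^\xi$ be the $K$-form of $V$ on whose points $\sigma\in\Gal_K$ acts by $y\mapsto\sigma(y)\xi(\sigma)^{-1}$. Put
\begin{equation}\label{def vol}
\vol(V,\xi):=\int_{V^\xi(K)}|dx|=\int_{\CO_K}\#\{y\in V_x(\oF):\ \sigma(y)=y\,\xi(\sigma)\text{ for all }\sigma\}\,dx.
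\end{equation}
The last integrand is locally constant, so $\vol(V,\xi)\in\BZ[1/p]$.

Put $e_k=(\ell-1)\ell^{2k}$. If $b>0$ is divisible by $e_k$, then for every integer $s$
\begin{equation}\label{geometric sum}
Q^b\equiv1,\qquad\sum_{i=0}^{b-1}Q^{si}\equiv0\pmod{\ell^k}.
\end{equation}
We say that $K$ is \emph{$k$-large for $V$} if $(V,x)$ is defined over a field $K_0$ with $F\subset K_0\subset K$, and $V$ has a semistable formal model over a finite extension $K'\subset KF^{\ur}$ of $K_0$ such that $2e_k$ divides $[KF^{\ur}:K'F^{\ur}]$.

\begin{lem}\label{lem tame}
Assume that $K$ is $k$-large for $V$ and that $\xi$ is trivial on $P_K$. Then modulo $\ell^k$,
$$Q\vol(V,\xi)\equiv\begin{cases}\Lef(w,\xi(w);V)&\text{if $\xi$ is unramified,}\\0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
The affinoid $V_C$ has a unique minimal semistable model, obtained from any other by contracting rational components \cite{Duc,Tem}. It is defined over an unramified extension of $K'$, and it is preserved by $\Gamma$ and $\Gal_K$. Insert a component in the middle of each node. We get a semistable model over a finite unramified extension of $K$, preserved by $\Gamma\times\Gal_K$, with the following properties. We write $v=v_K$.
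\begin{itemize}
\item The residue class of a closed point is a disc $\{v(t)>0\}$ or an annulus $\{0<v(t)<b\}$, with a coordinate $t$ defined over an unramified extension of $K$.
\item No element of $\Gamma\times\Gal_K$ exchanges the two ends of an annulus.
\item Since $dx$ has no zeros, $v(dx/dt)=\delta$ on a disc and $v(t\,dx/dt)=\delta+s\,v(t)$ on an annulus, for integers $\delta$ and $s$.
\item All the numbers $b$ and $\delta$ are divisible by $e_k$. Indeed, before subdividing they were valuations of elements of $K'F^{\ur}$, hence divisible by $2e_k$.
\end{itemize}
A point of $V^\xi(K)$ reduces to one of the finitely many points $z$ of the special fibre that are fixed by the twisted Galois action. As $I_K$ acts trivially on the special fibre, $z$ is fixed by $\xi(I_K)$, a group of order prime to $p$. We compute the contribution of each $z$ to $Q\vol(V,\xi)$.

\medskip
\noindent\emph{Smooth points.} Let $g\in\xi(I_K)$ have order $a$, and let $\zeta$ be the $a$-th root of unity lifting its eigenvalue on the cotangent line at $z$. Then $\sum_{i=0}^{a-1}\zeta^{-i}(g^i)^*t$ is a coordinate on the disc, and its zero is fixed by $g$. The action is free, so $g=1$. Thus smooth points occur only for unramified $\xi$. In that case the model descends to $V^\xi$, and the residue class of $z$ is an open unit disc over $K$. It contributes $Q\cdot Q^{-1-\delta}\equiv1$.

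\medskip
\noindent\emph{Nodes.} Choose a finite tame Galois extension $L/K$ over which $t$ is defined and $\xi$ becomes trivial, taking $L/K$ unramified if $\xi$ is. For the twisted action of $\sigma\in\Gal(L/K)$ on functions on the annulus, we can write
$$\sigma(t)=c_\sigma t(1+\varepsilon_\sigma),$$
where $c_\sigma\in L$ is a root of unity of order prime to $p$ and $|\varepsilon_\sigma|<1$ everywhere. The $c_\sigma$ form a cocycle, so $c_\sigma=\alpha/\sigma(\alpha)$ for some $\alpha\in L^\times$. By tameness there is $\theta\in\CO_L$ of trace one. Then
$$t'=\sum_\sigma\sigma(\theta\alpha t)=\alpha t\Big(1+\sum_\sigma\sigma(\theta)\varepsilon_\sigma\Big)$$
is an invariant coordinate. The residue class of $z$ in $V^\xi$ is therefore the annulus $\{\kappa<v(t')<\kappa+b\}$ over $K$, where $\kappa=v(\alpha)$. It contributes
\begin{equation}\label{annulus}
(Q-1)\sum_{i\in\BZ,\ \kappa<i<\kappa+b}Q^{-\delta-s(i-\kappa)}.
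\end{equation}
The exponents are integers, being valuations of elements of $K$.

If $\xi$ is unramified, then $\kappa\in\BZ$ and \eqref{annulus} is congruent to $1-Q$ by \eqref{geometric sum}. If $\xi$ is ramified, we claim that $\kappa\notin\BZ$. Otherwise we could take $\alpha$ to be a unit, so that $c_\sigma=1$ on inertia. Every $g\in\xi(I_K)$ would then satisfy $|g^*t/t-1|<1$. The average of $t$ over $\xi(I_K)$ would be an invariant coordinate, contradicting freeness. So the sum in \eqref{annulus} is a geometric progression with exactly $b$ terms, and it vanishes modulo $\ell^k$.

\medskip
This settles the ramified case. In the unramified case we have found
$$Q\vol(V,\xi)\equiv\#\{\text{smooth }z\}+(1-Q)\,\#\{\text{nodes }z\}.$$
The trace of Frobenius on nearby cycles is $1$ at a smooth point and $1-Q$ at a node with rational branches. By the comparison with nearby cycles \cite[\S\S3.5, 5.7]{Hub96} and Grothendieck's trace formula, the right side is $\Lef(w;V^\xi)=\Lef(w,\xi(w);V)$.
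\end{proof}

\subsection{Wild twists}

For $\gamma\in\Gamma$, let $p_\xi(\gamma)$ be the measure of $\{\tau\in P_K:\xi(w\tau)=\gamma\}$.

\begin{prop}\label{prop wild}
Assume that $K$ is $k$-large for $V/P$ for every $p$-subgroup $P$ of $\Gamma$. Then for all $\gamma\in\Gamma$,
$$Q\sum_{\xi:\Gal_K\to\Gamma}p_\xi(\gamma)\vol(V,\xi)\equiv\Lef(w,\gamma;V)\pmod{\ell^k}.$$
\end{prop}

\begin{proof}
Define the \emph{type} of $\xi$ to be the triple $(H,P,c)$ with $H=\xi(\Gal_K)$, $P=\xi(P_K)$ and $c=\xi(w)P$. Then $p_\xi(\gamma)$ is $|P|^{-1}$ if $\gamma\in c$ and $0$ otherwise, so it depends only on the type. Let $S(H,P,c)$ be the sum of $Q\vol(V,\xi)$ over the $\xi$ of a given type. By Lemma \ref{lem tame}, the types with $P=1$ already contribute $\Lef(w,\gamma;V)$. It remains to show that $S(H,P,c)\equiv0$ when $P\neq1$. We argue by induction on $|H|+|P|$.

Let $\Xi$ be the set of $\xi$ with $\xi(\Gal_K)\subset H$, $\xi(P_K)\subset P$ and $\xi(w)\in c$. The group $H/P$ acts freely on $V/P$. Consider a point of $V/P$ on which $\Gal_K$ acts through a homomorphism $\eta:\Gal_K\to H/P$. It has $|P|$ preimages in $V$, and on each of them $\Gal_K$ acts through a unique lift of $\eta$ to $H$. Hence by \eqref{def vol}
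$$\sum_{\xi\in\Xi}Q\vol(V,\xi)=|P|\sum_{\eta}Q\vol(V/P,\eta),$$
where $\eta$ runs over the homomorphisms trivial on $P_K$ with $\eta(w)=c$. Exactly one of these is unramified. By Lemma \ref{lem tame} for $V/P$, the right side is congruent to
$$|P|\Lef(w,c;V/P)=\sum_{\gamma'\in c}\Lef(w,\gamma';V).$$
By Lemma \ref{lem tame} for $V$, this is also congruent to the contribution of the tame elements of $\Xi$. So the wild elements of $\Xi$ contribute zero:
$$\sum_{H'\subset H,\ 1\neq P'\subset P,\ c'\subset c}S(H',P',c')\equiv0.$$
All terms other than $S(H,P,c)$ vanish by induction.
\end{proof}

\subsection{Families of curves}

Let $E$ be a finite extension of $F$. We regard $\BB^i$ over $E$ as a family of discs over $\BB^{i-1}$. If $X$ lies over $\BB^i$ and $x'\in\BB^{i-1}(\oF)$, we write $X_{x'}$ for the fibre, which is defined over $E(x')$.

\begin{lem}\label{lem uniform}
Let $V$ be a quasi-compact open subset of an affinoid $X$ \'etale over $\BB^i$. There is a constant $c$ such that every fibre $V_{x'}$ has a semistable formal model over an extension of $E(x')$ of degree at most $c$.
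\end{lem}

\begin{proof}
The ring of $X$ has the form $E\langle x_1,\dots,x_i,y_1,\dots,y_a\rangle/(f_1,\dots,f_a)$ with $\det(\partial f/\partial y)$ invertible \cite[\S1.7]{Hub96}. A small perturbation of the $f$'s does not change $X$ over $\BB^i$, so we may take them to be polynomials. Similarly, $V$ is a finite union of rational subsets, which we may define by polynomials. Let $\mathcal X$ be the affine variety $\{f=0,\ \det(\partial f/\partial y)\neq0\}$. Then $V$ is a finite union of subsets of $\mathcal X^{\mathrm{an}}$ defined by inequalities $|g|\leqslant|g'|$, with $g$ and $g'$ in a fixed finite set $S$ of polynomials.

The smooth curves $\mathcal X_{x'}$ form an algebraic family. So the number of their geometric components, the genera and numbers of points at infinity of these components, and the degrees on them of the functions in $S$ are bounded independently of $x'$. On the smooth completion of each component, mark the points at infinity and the zeros of those $g\in S$ that do not vanish identically. Mark also the fibres of $x_i$ over $0$ and $1$, so that there are at least three marked points. Fix an odd prime $\ell'\neq p$. Over an extension $K'$ of $E(x')$ of bounded degree, the components, the marked points and the $\ell'$-torsion of the Jacobians are rational. The marked curves then have stable models over $K'$ \cite{DM}.

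By the slope formula \cite[\S5]{BPR}, each $\log|g|$ factors through the retraction onto the skeleton of the marked curve. It is affine on each edge and ray, with integer slope bounded by the degree of $g$, and its values at the vertices lie in $\log|K'^\times|$. Hence $V_{x'}$ is the preimage of a closed subgraph whose endpoints have bounded denominators with respect to the value group of $K'$. After a further extension of bounded degree we can make these endpoints vertices. Then $V_{x'}$ is the generic fibre of an open formal subscheme of a semistable model.
\end{proof}

\begin{lem}\label{lem strata}
Let $\CG$ be a flat constructible sheaf of $R$-modules on $\BB^i$. There is a finite partition of $\BB^i$ into locally closed constructible sets $Z$, each equipped with the following data:
\begin{itemize}
\item an affinoid $X$ \'etale over $\BB^i$, with a free action of a finite group $\Gamma$ over $\BB^i$;
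\item $\Gamma$-stable quasi-compact open sets $V'\subset V\subset X$ such that $T=V\smallsetminus V'$ is a $\Gamma$-torsor over $Z$;
\item an $R[\Gamma]$-module $M$, finite and free over $R$, such that $\CG|_Z$ is the local system associated with $T$ and $M$.
\end{itemize}
\end{lem}

\begin{proof}
Such data on $Z$ restrict to any locally closed constructible subset of $Z$. By compactness of the constructible topology, it suffices to find one such $Z$ through each point $x$.

There is a locally closed constructible set $Z_0\ni x$ on which $\CG$ is locally constant. Choose an \'etale neighbourhood of $x$ on which $\CG|_{Z_0}$ becomes constant. By \cite[Lemma 2.2.8]{Hub96} we may take it to be a quasi-compact open subset of a finite \'etale cover of a rational subset $U\ni x$. Passing to a Galois closure and shrinking $Z_0$, we get a torsor $X\to U$ under a finite group $\Gamma_0$ and a quasi-compact open $X'\subset X$ with two properties: the translates of $X'$ cover the preimage $X_0$ of $Z_0$, and $\CG$ is constant on $X'\cap X_0$.

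Partition $X_0$ according to which translates of $X'$ contain a given point. The pieces are permuted by $\Gamma_0$, and $\CG$ is constant on each. Take a piece meeting the fibre over $x$ and trivialize $\CG$ on it, with stalk $M$. The stabilizer of the piece acts on this sheaf through a locally constant cocycle with values in the finite group $\mathrm{Aut}(M)$, and it permutes the level sets of the cocycle. Let $T$ be a level set meeting the fibre over $x$, and let $\Gamma$ be its stabilizer. Distinct translates of $T$ are disjoint, so $T$ is a $\Gamma$-torsor over its image $Z$. On $T$ the cocycle is a homomorphism $\Gamma\to\mathrm{Aut}(M)$. Finally, write $T$ as a closed constructible subset of a quasi-compact open set, let $V$ be the intersection of the $\Gamma$-translates of that open set, and put $V'=V\smallsetminus T$.
\end{proof}

By Lemma \ref{lem strata} and Krasner's lemma, $t_\CG$ is locally constant on $W_K\times\CO_K^i$ for every finite extension $K/E$. So all the integrals below are finite sums.

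\begin{prop}\label{prop one step}
Let $\CG\in D_{ctf}(\BB^i,R)$. There is a constant $c$ with the following property. For every $x'\in\BB^{i-1}(\oF)$ there is an extension $K''/E(x')$ of degree at most $c$ such that
$$Q\int_{P_K}\int_{\CO_K}t_\CG\big(w\tau,(x',x)\big)\,dx\,d\tau=\Lef\big(w;\{x'\}\times\BB^1,\CG\big)$$
for every finite extension $K/E(x')$ with $K''\subset KF^{\ur}$ and every Frobenius lift $w$ for $K$. Here $Q$ is the order of the residue field of $K$.
\end{prop}

\begin{proof}
Both sides are additive, and we may take the compositum of finitely many fields $K''$. So we may assume that $\CG$ is the extension by zero of a local system on one stratum $Z$ of Lemma \ref{lem strata}. Put $k'=k+v_\ell(|\Gamma|)$. Apply Lemma \ref{lem uniform} to $V/P$ and $V'/P$ for all $p$-subgroups $P\subset\Gamma$, and let $K'$ be the compositum of the resulting fields. Let $K''/K'$ be totally ramified of degree $2e_{k'}$. Then $[K'':E(x')]$ is bounded, and any $K$ as in the statement is $k'$-large for all the curves $V_{x'}/P$ and $V'_{x'}/P$.

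Let $x\in\CO_K$. The fibre of $T$ over $(x',x)$ is either empty or a $\Gamma$-torsor. In the second case $\Gal_K$ acts on each of its points $y$ through a homomorphism $\xi_y:\Gal_K\to\Gamma$. In both cases
$$t_\CG\big(w\tau,(x',x)\big)=\sum_{[\gamma]}n_\gamma(\tau,x)\Tr(\gamma^{-1}\mid M),\qquad n_\gamma(\tau,x)=\frac{\#\{y:\xi_y(w\tau)=\gamma\}}{|Z(\gamma)|}\in\{0,1\}.$$
By \eqref{def vol},
$$|Z(\gamma)|\int_{P_K}\int_{\CO_K}n_\gamma(\tau,x)\,dx\,d\tau=\sum_\xi p_\xi(\gamma)\big(\vol(V_{x'},\xi)-\vol(V'_{x'},\xi)\big).$$
Apply Proposition \ref{prop wild} modulo $\ell^{k'}$ and divide by $|Z(\gamma)|$. We obtain
$$Q\int_{P_K}\int_{\CO_K}n_\gamma(\tau,x)\,dx\,d\tau\equiv\frac{\Lef(w,\gamma;V_{x'})-\Lef(w,\gamma;V'_{x'})}{|Z(\gamma)|}\pmod{\ell^k}.$$
By (L3), the left side of the proposition is therefore
$$\Lef(w;V_{x'}/\Gamma,\CL_M)-\Lef(w;V'_{x'}/\Gamma,\CL_M).$$
This equals the right side, by the exact sequence $0\to f'_!\CL_M\to f_!\CL_M\to\CG\to0$, where $f$ and $f'$ are the maps from $V/\Gamma$ and $V'/\Gamma$ to $\BB^i$.
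\end{proof}

\subsection{Proof of Theorem \ref{thm volume}}

The case $d=0$ is clear, since $P_{F_1}$ acts trivially on the finite set $Y(\oF)$ for $N$ large. Let $d\geqslant1$ and fix $k$. For $0\leqslant i\leqslant d$, let $f_i:Y\to\BB^i$ be given by the first $i$ coordinates, and put $\CG_i=Rf_{i!}R$. By (L1), $\CG_i\in D_{ctf}(\BB^i,R)$ and
$$t_{\CG_d}=n_Y,\qquad t_{\CG_{i-1}}(w',x')=\Lef(w';\{x'\}\times\BB^1,\CG_i).$$
Let $c$ be a constant for which Proposition \ref{prop one step} holds for $\CG_1,\dots,\CG_d$, and let $N\geqslant cj[E:F]$. Then $E\subset K_1(w\tau)$ for all $\tau\in P_{F_1}$. Put $I_0=\Lef(w;Y,R)$ and, for $i\geqslant1$,
$$I_i=\int_{P_{F_1}}\int_{\CO_{K_1(w\tau)}\times\dots\times\CO_{K_i(w\tau)}}t_{\CG_i}(w\tau,x)\,dx\,d\tau\in R.$$
We claim that $q^jI_i=I_{i-1}$.

For $i=1$ this is Proposition \ref{prop one step} with $K=K_1(w)$. Indeed $[K'':F]\leqslant c[E:F]\leqslant N$, so $K''\subset F_1\subset KF^{\ur}$.

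Let $i\geqslant2$. By invariance of Haar measure, we may replace $\tau$ by $\tau\tau'$ in $I_i$ and average over $\tau'\in P_{F_i}$. This does not change the fields $K_1(w\tau),\dots,K_i(w\tau)$. Fix $\tau$ and $x'=(x_1,\dots,x_{i-1})$, and put $K=K_i(w\tau)$, so that $P_K=P_{F_i}$. Since $E(x')\subset K_{i-1}(w\tau)$, the field $K''$ attached to $x'$ satisfies
$$[K'':F]\leqslant cj[F_{i-1}:F]\leqslant N[F_{i-1}:F].$$
Hence $K''\subset F_i\subset KF^{\ur}$. Proposition \ref{prop one step}, for the Frobenius lift $w\tau$, shows that $q^j$ times the integral over $\tau'$ and $x_i$ is $t_{\CG_{i-1}}(w\tau,x')$. This proves the claim.

Thus $q^{jd}\Av_{N,w}(n_Y)\equiv\Lef(w;Y)$ modulo $\ell^k$ for all large $N$, by (L2). As $k$ was arbitrary, the theorem follows. \qed

\subsection{Proof of the geometric side}

To prove Theorem \ref{thm expansions}(i), we may assume that $h$ is the characteristic function of the class of $g\in\GL_n(\CO/\varpi^m)$. Consider the twist $Y_g$ of \S\ref{LT spaces}, with its \'etale map $u/\lambda$ to $\BB^{n-1}$. Let $w'=w\tau$ fix $x$ and $\lambda$. The points of $Y_g$ over $x$ fixed by $w'$ are the bases of $X_{\lambda x}[\varpi^m]$ in which $w'$ has matrix $g$. Therefore
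$$n_{Y_g}(w',x)=|Z(g)|\;h\big(g_\gamma(w',\lambda x)\big).$$
Since $J(\gamma,w,h)=\Lef(w;Y_g)/|Z(g)|$, the assertion is Theorem \ref{thm volume} for $Y_g$. \qed

\section{Applications}\label{applications}

\begin{proof}[Proof of Corollary \ref{cor both ways}]
An element in the support of $h_m$ is regular elliptic. It has the characteristic polynomial of $1+\varpi^mY'\in U_m$ for some uniformizer $Y'$ of $D$. So $\int\Theta_\rho(g)h_m(g)\,dg=\dim\rho$, and (i) follows from Theorem \ref{thm reciprocity}.

For (ii), recall that $J(\cdot,\cdot,h_m)$ is a class function on $\Delta$, and that $\Delta$ surjects onto $D^\times$. Both sides of (ii) are therefore locally constant functions on $\{v(\gamma)=j\}$ that are invariant under $D^\times$-conjugation. It suffices to compare their integrals against $\Theta_{\rho'}$ for each $\rho'\in\Irr(D^\times)$. By Theorem \ref{thm reciprocity}, we must show that
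$$\dim(\rho)\int_{v(\gamma)=j}\Theta_{\rho'}(\gamma)\Theta_\rho(\gamma^{-1})\,d\gamma=\Big(\int\Theta_{\rho'}h_m\Big)\int_{\deg w=j}\Tr\phi_{\rho'}(w^{-1})\Tr\phi_\rho(w)\,dw .$$
The integral on the left is $\sum\eta(\varpi)^j$, summed over the unramified characters $\eta$ of $F^\times$ with $\rho'\simeq\rho\otimes\eta$. The last integral on the right is the same sum over the unramified $\eta$ for which $\phi_\rho\otimes\eta$ occurs in $\phi_{\rho'}$. Since $\phi_\rho$ is irreducible of dimension $n$, the two sets of characters coincide. If they are nonempty, $\rho'$ is an unramified twist of $\rho$, and then $\int\Theta_{\rho'}h_m=\dim\rho$.
\end{proof}

\begin{rmk}
Taking $\gamma=\varpi$ in (ii) gives $(\dim\rho)^2$, so (ii) determines the whole character of $\rho$ from its parameter. Combining (i) and (ii), one can express the elliptic character of any supercuspidal functorial lift between general linear groups in terms of the characters of the discrete series being lifted. This covers tensor products, symmetric powers, and base change or induction along extensions that need not be Galois.
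\end{rmk}

\section{The local $r$-trace formula}\label{r trace}

\subsection{The coefficients}

Let $\CA$ be the quotient of the group algebra $\BC[D^\times/U_m]$ by the relations $z=\chi(z)$, $z\in F^\times$. We assume that $\chi$ is trivial on $1+\varpi^m\CO$, since otherwise there is nothing to prove. Then $\CA$ is a semisimple algebra with basis $S_m$. Its simple modules are the $\rho\in\Irr(D^\times)$ trivial on $U_m$ with central character $\chi$. Let $\langle\gamma\rangle\in\CA$ be the average of the conjugates of $\gamma$, which acts on $\rho$ by the scalar $\Theta_\rho(\gamma)/\dim\rho$. For $\deg w=j\geqslant1$, define central elements of $\CA$ by
$$z(w,h):=q^{-j(n-1)/2}\int_{v(\gamma)=j}J(\gamma,w,h)\langle\gamma\rangle\,d\gamma,\qquad z(w):=z(w,h_m).$$
By Newton's identities, there are an integer $\nu$ and a polynomial $\Phi_r$ with rational coefficients such that
$$\Tr r(g)=\det(g)^{-\nu}\,\Phi_r(\Tr g,\Tr g^2,\dots,\Tr g^n),\qquad g\in\GL_n(\BC).$$
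Put
$$z_r(w):=\chi(a(w))^{-\nu}\,\Phi_r\big(z(w),z(w^2),\dots,z(w^n)\big).$$

We need one more test function, to remove a factor $\dim\rho$. Let $\psi$ be a character of $F$ that is trivial on $\CO$ but not on $\varpi^{-1}\CO$. Consider the character $g\mapsto\psi(\varpi^{-2k}\sum_ig_{i,i+1})$ of $1+\varpi^kM_n(\CO)$. Let $h'_k$ be the average of the $\GL_n(\CO)$-conjugates of the associated idempotent. For an irreducible representation $\pi'$ of $\GL_n(F)$ and $k$ large, $\Tr\pi'(h'_k)$ is $1$ if $\pi'$ is generic and $0$ otherwise \cite{Rod,MW,Var}. Since $\CA$ has finitely many simple modules, Theorem \ref{thm expansions}(ii) shows that
$$y(w):=(-1)^{n-1}z(w,h'_k)$$
is independent of $k$ for $k$ large. Let $\mathrm{std}^\vee$ be the dual of the standard representation, and set
$$A_j:=\int_{\deg w=j}z_r(w)\,dw,\qquad B_j:=\int_{\deg w=j}y(w)\,z_{\mathrm{std}^\vee}(w)\,dw .$$
We shall see that $A(X)=\sum_{j\geqslant1}A_jX^j$ and $B(X)=\sum_{j\geqslant1}B_jX^j$ are rational functions with simple poles. Write $[A]_\mu$ for the value of $(1-\mu X)A(X)$ at $X=\mu^{-1}$, and similarly for $B$. The coefficients of Theorem \ref{thm r trace} are defined by the following identity in $\CA$:
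\begin{equation}\label{def ar}
\sum_{\gamma\in S_m}a_r(\gamma)\,\gamma:=[B]_1\cdot\big([A]_1-[A]_q\big).
\end{equation}
By Theorem \ref{thm expansions}(i), every number $J$ used here is a limit of averages over formal modules.

\subsection{Proof of Theorem \ref{thm r trace}}

Let $\pi\in\Pi_2(G,\chi)$ have level at most $m$, and let $\rho$ be the corresponding simple $\CA$-module. By Corollary \ref{cor both ways}(i), $z(w)$ acts on $\rho$ by $\Tr\phi_\rho(w^{-1})$. Together with Theorem \ref{thm expansions}(ii) for $h'_k$, this gives
$$\rho(z_r(w))=\Tr r(\phi_\rho(w^{-1})),\qquad\rho(y(w))=\frac{\Tr\sigma_0(w^{-1})}{\dim\rho}.$$
Let $\sigma$ be a semisimple representation of $W_F$. Let $n_\mu(\sigma)$ be the multiplicity in $\sigma$ of the unramified character that sends a geometric Frobenius to $\mu$. Averaging over inertia gives
$$\int_{\deg w=j}\Tr\sigma(w^{-1})\,dw=\sum_\mu n_\mu(\sigma)\,\mu^j .$$
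It follows that $A(X)$ and $B(X)$ are rational with simple poles, and that
$$\rho([A]_\mu)=n_\mu(r\circ\phi_\rho),\qquad\rho([B]_1)=\frac{n_1(\sigma_0\otimes\phi_\rho^\vee)}{\dim\rho}=\frac1{\dim\rho}.$$
The last equality holds because $\sigma_0$ occurs exactly once in $\phi_\rho$.

Write the composite of $r$ with the parameter of $\pi$ on $W_F\times\mathrm{SL}_2(\BC)$ as $\bigoplus_{k\geqslant1}\tau_k\boxtimes\mathrm{Sym}^{k-1}$. The $\tau_k$ are unitary because $\chi$ is. Since $L(s,\pi,r)=\prod_kL(s+\frac{k-1}2,\tau_k)$, we have $m_r(\pi)=n_1(\tau_1)$. On the other hand,
$$r\circ\phi_\rho=\bigoplus_{k\geqslant1}\ \bigoplus_{i=0}^{k-1}\tau_k|\cdot|^{\frac{k-1}2-i}.$$
So $n_1(r\circ\phi_\rho)$ is the sum of the $n_1(\tau_k)$ over odd $k$, and $n_q(r\circ\phi_\rho)$ is the same sum over odd $k\geqslant3$. Their difference is $m_r(\pi)$.

The element \eqref{def ar} therefore acts on $\rho$ by the scalar $m_r(\pi)/\dim\rho$. Taking traces gives
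$$m_r(\pi)=\sum_{\gamma\in S_m}a_r(\gamma)\Theta_\rho(\gamma)=\epsilon_G\sum_{\gamma\in S_m}a_r(\gamma)\Theta_\pi(\gamma).$$
Multiply by $\Tr\pi(f)$ and sum over $\pi$. By \eqref{orbital}, we obtain the expansion of $I^r_{disc}(f)$. \qed

\begin{rmk}
The same proof applies to a product of inner forms of general linear groups and any representation $r$ of its dual group. One works in the tensor product of the algebras $\CA$, with one factor $[B]_1$ for each group. In particular, it gives a geometric expansion for the poles of the $L$-functions of arbitrary multiple tensor products.
\end{rmk}

\begin{rmk}
Let $n$ be even, $\chi=1$ and $r=\wedge^2$. By \cite{BW}, $m_r(\pi)$ is then the multiplicity of the generalized Shalika model. So on characters of level at most $m$, the distribution defined by \eqref{def ar} agrees with the integral over elliptic tori found there. That integral is an evaluation of our limits in closed form. We do not know for which other $r$ such an evaluation exists.
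\end{rmk}

\end{document}
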